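# Sharp Minimax Estimation of Individual Covariance Eigenvalues in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately a given eigenvalue of a $p\times p$ covariance matrix can be estimated from $n$ observations when $p/n\to\gamma$ and nothing is known about gaps or multiplicities. For Gaussian data we find the exact minimax logarithmic error of every interior eigenvalue, and a closed-form estimator that attains it for all of them at once. When $\gamma<1$, the minimax value of the largest error over the whole spectrum is $\operatorname{artanh}\sqrt\gamma$. This is half the error of the best common multiple of the sample eigenvalues.

## 1 Introduction

Covariance eigenvalues are basic parameters in principal component analysis, factor models, array processing and portfolio choice; see Johnstone and Paul (2018) for a survey. When the dimension is comparable to the sample size, the sample eigenvalues are biased by a constant factor. The distribution of the population eigenvalues can still be recovered. This does not recover the $k$-th eigenvalue, however, because a negligible error in the distribution can move an eigenvalue from one end of a gap to the other.

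This article finds the best possible worst-case accuracy for an individual eigenvalue. If $k/p\to w\in(0,1)$, the $k$-th eigenvalue can be placed in an interval whose endpoints have an explicit ratio $\kappa(\gamma,w)$, and no smaller ratio is possible. The optimal procedure combines all the sample eigenvalues through their Stieltjes transform. It has three useful features. First, it needs no optimization and no knowledge of clusters. Second, its intervals cover simultaneously over $k$. Third, its validity requires only a finite fourth moment.

Earlier work on general spectra controls an average error. El Karoui (2008) estimates the population spectral distribution consistently and points out that isolated eigenvalues may be missed. Ledoit and Wolf (2015) prove consistency in mean square over the index, and Kong and Valiant (2017) give finite-sample $\ell_1$ bounds. Results on particular eigenvalues rely on structure. Mestre (2008) assumes finitely many distinct values with known multiplicities and separated sample clusters, and Li and Yao (2014) relax the separation. For finite-rank perturbations of the identity, Baik, Ben Arous and Péché (2005) and Baik and Silverstein (2006) locate the phase transition. Onatski, Moreira and Hallin (2013) show that a spike below it cannot be detected consistently, and Cai, Ma and Wu (2015) obtain minimax rates for sparse spikes. To our knowledge, neither the minimax error of an interior eigenvalue nor the minimax maximal error over the spectrum has been determined. We obtain both, with exact constants.

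Our proofs build on several ideas from random matrix theory. The number $\kappa$ is the point at which two sample clusters split, as studied by Silverstein and Combettes (1992) and Mestre (2008). The estimator is related to the shrinkage formula of Ledoit and Péché (2011). The upper bound combines exact separation (Bai and Silverstein, 1999) with a new sharp inequality between population quantiles and the Stieltjes transform. The lower bound drives two eigenvalue diffusions with the same noise, as Bourgade, Erdős, Yau and Yin (2016) do for Wigner matrices, and uses a Nash-type inequality in the spirit of Erdős and Yau (2015). Those papers study local statistics, whereas we need a total variation bound for the entire spectrum.

Section 2 describes the model and the estimator. Section 3 gives the upper bound and Section 4 the matching lower bound. Section 5 concludes. The proofs are in the Appendix.

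We write $c$ and $C$ for positive constants that may change from line to line, $\mathbb C^+$ for the upper half-plane, and $d_{TV}$ for total variation distance. The spectral distribution of a symmetric matrix is the empirical distribution of its eigenvalues.

## 2 Setup

We observe a $p\times n$ matrix $X$ whose columns have covariance $\Sigma$. Let $\lambda_1\ge\dots\ge\lambda_p$ be the eigenvalues of $\Sigma$, and let $\ell_1\ge\dots\ge\ell_n$ be those of $X^\top X/n$. The nonzero $\ell_j$ are the nonzero sample covariance eigenvalues.

**Assumption 1.** $X=\Sigma^{1/2}Z$, where the entries of $Z$ are i.i.d. from a fixed real law with mean zero, variance one and finite fourth moment. Also $p/n\to\gamma\in(0,\infty)$.

**Assumption 2.** $\Sigma\in\mathcal S_M=\{\Sigma: M^{-1}I\preceq\Sigma\preceq MI\}$ for a fixed $M>1$.

Assumption 2 allows any pattern of gaps and multiplicities, and it does not require a limiting spectral distribution.

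For $w\in[0,1]$ with $\gamma w<1$, let $\kappa=\kappa(\gamma,w)>1$ solve
$$(\kappa-1)^{2/3}=\{\gamma(1-w)\}^{1/3}+\{\gamma w\kappa^2\}^{1/3}.\tag{2.1}$$
Dividing by $\kappa^{2/3}$ shows that the solution exists, is unique and is continuous in $(\gamma,w)$. Set $\kappa=\infty$ if $\gamma w\ge1$. For $0<a<b$ and $0<w<1$,
$$\min_{a<\xi<b}\gamma\Big\{\frac{(1-w)a^2}{(\xi-a)^2}+\frac{wb^2}{(b-\xi)^2}\Big\}=\frac{\big[\{\gamma(1-w)a^2\}^{1/3}+\{\gamma wb^2\}^{1/3}\big]^3}{(b-a)^2}.\tag{2.2}$$
This minimum exceeds one exactly when $b/a<\kappa$. Thus $\kappa$ is the ratio at which population eigenvalues $a$ and $b$, in proportions $1-w$ and $w$, begin to produce two sample clusters.

When $\kappa$ is finite, factor it as $\kappa_-\kappa_+$, where
$$\kappa_-=1+\{\gamma(1-w)(\kappa-1)\}^{1/3},\qquad \kappa_+=\kappa/\kappa_-.$$
By (2.1), $\kappa-\kappa_-=\{\gamma w\kappa^2(\kappa-1)\}^{1/3}$, so both factors are at least one. Write $\kappa_{k,\pm}$ for their values at $(p/n,k/p)$.

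For a bandwidth $\eta>0$, define
$$\hat R_k=\Big|\frac1n\sum_{j=1}^n\frac1{\ell_j-\ell_k(1+i\eta)}\Big|^{-1},\qquad \hat\lambda_k=\hat R_k\sqrt{\kappa_{k,+}/\kappa_{k,-}}.\tag{2.3}$$

## 3 Asymptotic Properties

**Theorem 3.1.** *Let Assumptions 1 and 2 hold. Fix $\varepsilon>0$ and $\delta\in(0,1)$, and put $K_n=\min\{p,\lfloor(1-\delta)n\rfloor\}$. There is $\eta_0=\eta_0(\gamma,M,\delta,\varepsilon)>0$ such that, for each fixed $\eta\in(0,\eta_0)$,*
$$\inf_{\Sigma\in\mathcal S_M}\mathbb P_\Sigma\Big(e^{-\varepsilon}\hat R_k/\kappa_{k,-}\le\lambda_k\le e^{\varepsilon}\kappa_{k,+}\hat R_k\ \text{ for all }k\le K_n\Big)\to1 .$$

We make three remarks. First, on the displayed event,
$$|\log(\hat\lambda_k/\lambda_k)|\le\tfrac12\log\kappa(p/n,k/p)+\varepsilon\qquad\text{for all }k\le K_n.$$
If $\gamma<1$, we may choose $\delta$ so that this covers the whole spectrum. Second, a diagonal argument gives a sequence $\eta_n\to0$ for which the conclusion holds for all $\varepsilon$, $\delta$ and $M$. The procedure then does not depend on $M$. Third, $\hat R_k^2/\ell_k$ is an empirical version of the Ledoit–Péché shrinkage of $\ell_k$. So $\hat R_k$ is the geometric mean of a sample eigenvalue and its nonlinear shrinkage.

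## 4 Optimality

**Assumption 3.** The entries of $Z$ are standard normal.

For a diagonal matrix $D$, let $\mathbb Q_D$ be the law of $X$ when $\Sigma=ODO^\top$ and $O$ is an independent Haar orthogonal matrix.

**Theorem 4.1.** *Let Assumptions 1 and 3 hold, let $k/p\to w\in(0,1)$, and let $0<a<b$ satisfy $b/a<\kappa(\gamma,w)$. For every $\varepsilon>0$ there are diagonal matrices $D$ and $D'$, depending on $n$ and with spectra in $[a,b]$, such that for large $n$*
$$\lambda_k(D)=b,\qquad\lambda_k(D')\le a+\varepsilon,\qquad d_{TV}(\mathbb Q_D,\mathbb Q_{D'})\le\varepsilon.$$

Moving one eigenvalue from $b$ to $a$ is not enough for this conclusion, since the trace then retains some power. We cancel the effect of the move by slightly shifting $O(\sqrt n)$ other eigenvalues that lie near $a$.

The main result follows. The infima are over all estimators based on $X$.

**Theorem 4.2.** *Let Assumptions 1–3 hold.*

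*(i) If $k/p\to w\in(0,1)$, then*
$$\lim_{n\to\infty}\inf_T\sup_{\Sigma\in\mathcal S_M}\mathbb E_\Sigma\Big|\log\frac{T}{\lambda_k}\Big|=\min\Big\{\frac12\log\kappa(\gamma,w),\ \log M\Big\}.$$

*(ii) If $\gamma<1$, then*
$$\lim_{n\to\infty}\inf_{T_1,\dots,T_p}\sup_{\Sigma\in\mathcal S_M}\mathbb E_\Sigma\max_{k\le p}\Big|\log\frac{T_k}{\lambda_k}\Big|=\min\{\operatorname{artanh}\sqrt\gamma,\ \log M\}.$$

*In each part, when the first term is the minimum, it is attained by (2.3) with $\eta=\eta_n$, clipped to $[M^{-1},M]$.*

The term $\log M$ is the risk of ignoring the data. For comparison, at $\Sigma=I$ the extreme sample eigenvalues tend to $(1\pm\sqrt\gamma)^2$. Any common multiple of the sample eigenvalues therefore has maximal error at least $2\operatorname{artanh}\sqrt\gamma$. With $n=4p$, for example, the factor of error falls from $3$ to $\sqrt3$. The hardest eigenvalue lies inside the spectrum, at $w=(1+\sqrt\gamma)/2$.

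The intervals of Theorem 3.1 also cannot be shortened in the worst case by accepting a lower confidence level.

**Corollary 4.1.** *In the setting of Theorem 4.2(i), suppose $\kappa(\gamma,w)\le M^2$. Let $[L,U]\subset(0,\infty)$ be an interval with $\liminf_n\inf_{\Sigma\in\mathcal S_M}\mathbb P_\Sigma(L\le\lambda_k\le U)\ge1-\alpha$. Then, for every $\varepsilon>0$,*
$$\liminf_n\sup_{\Sigma\in\mathcal S_M}\mathbb P_\Sigma\big(U/L\ge\kappa(\gamma,w)-\varepsilon\big)\ge1-2\alpha.$$

## 5 Conclusion

The cluster-splitting ratio $\kappa(\gamma,w)$ is the exact resolution at which an interior covariance eigenvalue can be learned, and one explicit estimator attains it throughout the spectrum. Our results are first-order asymptotics for bounded spectra, and the lower bound is proved for Gaussian data. We do not study second-order terms or the finite-sample choice of bandwidth.

---

# Appendix

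## A Results from Random Matrix Theory

For $\gamma>0$ and a probability measure $H$ with compact support in $(0,\infty)$, put
$$\zeta_u(r)=\frac r{u-r},\qquad\psi(u)=u+\gamma u\int\zeta_u\,dH,\qquad\phi(u)=\gamma\int|\zeta_u|^2dH .$$
At real points outside the support of $H$, $\psi'=1-\phi$. Let $H_n$ be the spectral distribution of $\Sigma$. We use five known results.

**(A1)** (Marchenko and Pastur, 1967; Silverstein, 1995.) For $z\in\mathbb C^+$, the equation $\psi(u)=z$ has a unique solution $u(z)\in\mathbb C^+$. There is a compactly supported probability measure $F=F_{\gamma,H}$ on $[0,\infty)$ with $\int(y-z)^{-1}dF(y)=-1/u(z)$. If $H_n\to H$ weakly, the spectral distribution of $X^\top X/n$ converges to $F$ almost surely.

**(A2)** (Silverstein and Choi, 1995.) A real $x\ne0$ lies outside the support of $F$ if and only if $x=\psi(\xi)$ for a real $\xi\neq0$ outside the support of $H$ with $\phi(\xi)<1$. In that case $u(x)=\xi$.

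**(A3)** (Bai and Silverstein, 1999.) Under Assumptions 1 and 2, let $H_n\to H$. Let $\xi>0$ stay at a positive distance from the supports of the $H_n$, with $\phi(\xi)<1$. Suppose an open interval around $\psi(\xi)$ lies outside the support of $F_{p/n,H_n}$ for all large $n$. Then, almost surely for large $n$, $\#\{j:\ell_j>\psi(\xi)\}=\#\{j:\lambda_j>\xi\}$.

**(A4)** (Knowles and Yin, 2017, Theorem 3.12, weakened.) Let Assumptions 1–3 hold with $\gamma\ne1$, and suppose the support of $F_n=F_{p/n,H_n}$ in $(0,\infty)$ is one interval $[x^-,x^+]$. Suppose the following are bounded below uniformly in $n$: the numbers $x^-$ and $x^+-x^-$; the distances from $u(x^\pm)$ to the support of $H_n$; and the density at any fixed distance inside the edges. Define $x_i$ by $F_n((x_i,\infty))=(i-\frac12)/n$. Then, for large $n$,
$$\max_{i\le\min(p,n)}|\ell_i-x_i|\le n^{-1/2}$$
with probability at least $1-n^{-10}$. How large $n$ must be depends only on the constants in these conditions.

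**(A5)** (Bru, 1991.) Let $W_t$ be a $p\times n$ matrix of independent Brownian motions, with $d=|p-n|\ge1$ and $N=\min(p,n)$. If $Y_0$ has distinct positive singular values, those of $Y_0+W_t/\sqrt n$ remain distinct and positive. They solve
$$ds_i=\frac{d\beta_i}{\sqrt n}+\frac1{2n}\Big[\sum_{j\ne i}\Big(\frac1{s_i-s_j}+\frac1{s_i+s_j}\Big)+\frac d{s_i}\Big]dt,\qquad i\le N,\tag{A.1}$$
for independent Brownian motions $\beta_i$. The drift is locally Lipschitz on $\{s_1>\dots>s_N>0\}$, so (A.1) has a unique strong solution.

We also need the boundary behavior of $u$. The Hölder bound below parallels one of Biane (1997) for additive convolution.

**Lemma A.1.** *Let $H$ be supported in $[M^{-1},M]$. On $\mathbb C^+$,*
$$\phi(u(z))<1,\qquad \frac{|z|}{1+\sqrt\gamma}\le|u(z)|\le|z|+(\gamma+\sqrt\gamma)M.$$
*On bounded sets, $|u(z_1)-u(z_2)|\le C|z_1-z_2|^{1/3}$ with $C$ independent of $H$. Hence $u$ extends continuously to $\mathbb R$, and $F$ has density $\varrho=\operatorname{Im}u/(\pi|u|^2)$ on $(0,\infty)$.*

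*For $x>0$ and $u=u(x)$, we have $\psi(u)=x$ and $\phi(u)\le1$, with equality if $\operatorname{Im}u>0$. Moreover, with arguments taken in $[0,\pi]$,*
$$\pi F((x,\infty))=\arg u+\gamma\int\{\arg(u-r)-\arg u+\operatorname{Im}\zeta_u(r)\}\,dH(r).\tag{A.2}$$

*Proof.* We have $\psi(u)=u+\gamma\int r\,dH+\gamma\int r\zeta_u\,dH$, so $\operatorname{Im}\psi(u)=(1-\phi(u))\operatorname{Im}u$. This gives $\phi(u(z))<1$, and hence $\gamma\int|\zeta_u|\,dH\le\sqrt\gamma$. The bounds on $|u|$ follow from the two expressions for $\psi$.

For $u_j=u(z_j)$,
$$\operatorname{Re}\frac{z_1-z_2}{u_1-u_2}=1-\gamma\operatorname{Re}\int\zeta_{u_1}\zeta_{u_2}dH\ge\frac\gamma2\int|\zeta_{u_1}-\overline{\zeta_{u_2}}|^2dH\ge c|u_1-\bar u_2|^2\ge c|u_1-u_2|^2 .$$
This proves the Hölder bound.

As $z\to x$, the functions $\zeta_{u(z)}$ are bounded in $L^2(H)$. By Fatou's lemma, $\phi(u(x))\le1$ and $H$ has no atom at $u(x)$. These functions therefore converge in $L^1(H)$, and $\psi(u(x))=x$. If $\operatorname{Im}u(x)>0$, then $\operatorname{Im}\psi=0$ forces $\phi=1$.

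Finally,
$$\int\log(z-y)\,dF(y)=\log u+\gamma\int\{\log(u-r)-\log u+\zeta_u(r)\}\,dH(r).$$
Indeed, both sides have $z$-derivative $1/u$, and both equal $\log z+o(1)$ as $z\to i\infty$. Taking imaginary parts and letting $z\to x$ gives (A.2). ∎

## B Proof of Theorem 3.1

Step 1 reduces the theorem to a deterministic inequality, and Steps 2–4 prove that inequality.

**Step 1: Reduction.** Suppose the failure probability stays bounded away from zero along a sequence $\Sigma_n\in\mathcal S_M$. Passing to a subsequence, assume $H_n\to H$. Take the matrices $Z$ from one infinite array.

We first extend (A3). Let $\xi>0$ be a rational point outside the support of $H$ with $\phi(\xi)<1$, and let $h>0$ be small and rational. Form $\Sigma_n^\pm$ by moving every eigenvalue in $(\xi-h,\xi+h)$ to $\xi\pm h$. Both spectral distributions still converge to $H$. The corresponding functions $\psi$ and $\phi$ converge uniformly near $\xi$, so (A2) verifies the hypothesis of (A3). Since the eigenvalues of $Z^\top\Sigma Z$ are monotone in $\Sigma$, almost surely for large $n$
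$$\#\{j:\lambda_j\ge\xi+h\}\le\#\{j:\ell_j>\psi(\xi)\}\le\#\{j:\lambda_j>\xi-h\}.\tag{B.1}$$

Next, apply the theorem of Bai and Yin (1993) to $Z$ and to its first $K_n$ rows. Almost surely, all limit points of $\ell_k$ with $k\le K_n$ lie in
$$J=[M^{-1}(1-\sqrt{1-\delta})^2,\ M(1+\sqrt\gamma)^2].$$

With positive probability, failure occurs infinitely often. Fix such an outcome for which (A1), all the statements (B.1), and the last assertion hold. Choose failing indices $k=k_n$ and a further subsequence along which
$$k/p\to w,\qquad\lambda_k\to\lambda,\qquad\ell_k\to x\in J .$$
Then $F((x,\infty))=\gamma w\le1-\delta$ and $H((\lambda,\infty))\le w\le H([\lambda,\infty))$. We can thus write $H=H_-+H_+$, where $H_-$ has mass $1-w$ on $(0,\lambda]$ and $H_+$ has mass $w$ on $[\lambda,\infty)$.

By (B.1), for every rational $\xi>0$ outside the support of $H$ with $\phi(\xi)<1$,
$$\lambda>\xi\ \Rightarrow\ x\ge\psi(\xi),\qquad\lambda<\xi\ \Rightarrow\ x\le\psi(\xi).\tag{B.2}$$

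By (A1), $\hat R_k\to|u(x(1+i\eta))|$. By Lemma A.1, the logarithm of this limit is within $C\eta^{1/3}$ of $\log|u(x)|$, where $C$ depends only on $(\gamma,M,\delta)$. Choose $\eta_0\le1$ with $C\eta_0^{1/3}<\varepsilon$. We reach a contradiction once we prove, for $u=u(x)$, that
$$|u|/\kappa_-\le\lambda\le\kappa_+|u|.\tag{B.3}$$

**Step 2: A moment inequality.** Put
$$g(r)=|\zeta_u(r)|,\qquad A=\frac1{\kappa_--1},\qquad B=\frac{\kappa_+}{\kappa_+-1}=\frac\kappa{\kappa-\kappa_-}.$$
Since $|u-r|\ge\big||u|-r\big|$, we have $g<B$ on the support of $H_+$ if $\lambda>\kappa_+|u|$. Likewise, $g<A$ on the support of $H_-$ if $\lambda<|u|/\kappa_-$.

For $0<w<1$, the formulas of Section 2 give $\gamma(1-w)A^3=1/(\kappa-1)$ and $\gamma wB^3=\kappa/(\kappa-1)$. Consequently
$$\gamma wB^3=1+\gamma(1-w)A^3,\qquad\gamma(1-w)A^2+\gamma wB^2=1.\tag{B.4}$$
By Jensen's inequality and (B.4), each of the following conditions implies $\phi(u)=\gamma\int g^2dH<1$:

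(a) $\lambda>\kappa_+|u|$ and $\int g^3dH_-\le(1-w)A^3$;

(b) $\lambda<|u|/\kappa_-$ and $\int g^3dH_+\le wB^3$.

**Step 3: The case $\operatorname{Im}u>0$.** Here $\phi(u)=1$. The density of $F$ is positive near $x$ and $F((0,\infty))\le\gamma$, so $0<w<1$. Rescale so that $u=e^{i\alpha}$ with $0<\alpha<\pi$.

Let $\chi(r)=\arg(u-r)-\alpha$, which increases from $0$ to $\pi-\alpha$ as $r$ runs over $(0,\infty)$. Direct calculation gives
$$\sin\chi=g\sin\alpha,\qquad\chi'=\frac{\sin\alpha}{|u-r|^2},\qquad\operatorname{Im}\zeta_u=-g^2\sin\alpha\cos\alpha-\sin\chi\cos\chi .$$
Define
$$\Psi(\theta)=3\int_0^\theta\sin^2q\,dq=\tfrac32(\theta-\sin\theta\cos\theta).$$
Using $\phi(u)=1$, equation (A.2) becomes $\gamma w\Psi(\pi)=\Psi(\alpha)+\gamma\int\Psi(\chi)\,dH$. Since $\Psi(\pi)-\Psi(\chi)=\Psi(\pi-\chi)$,
$$\gamma\int\Psi(\pi-\chi)\,dH_+=\Psi(\alpha)+\gamma\int\Psi(\chi)\,dH_-.\tag{B.5}$$

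The ratio $\Psi(\theta)/\sin^3\theta$ increases from $1$ on $(0,\pi)$. To see this, note that its derivative has the sign of $\sin^3\theta-\Psi(\theta)\cos\theta$. That function vanishes at zero and has derivative $\Psi(\theta)\sin\theta>0$.

Suppose $\lambda>\kappa_+$. For $r\ge\lambda$,
$$\Psi(\pi-\chi(r))-\Psi(\alpha)=3\sin^3\alpha\int_r^\infty\frac{q^2\,dq}{|u-q|^4}\le3\sin^3\alpha\int_r^\infty\frac{q^2\,dq}{(q-1)^4}\le(B^3-1)\sin^3\alpha .$$
Combining this with (B.5), $\Psi\ge\sin^3$ and $\gamma w<1$, we get
$$\gamma\int g^3dH_-\le\frac{\gamma\int\Psi(\chi)\,dH_-}{\sin^3\alpha}\le\gamma w(B^3-1)-(1-\gamma w)=\gamma(1-w)A^3.$$
So (a) holds, contradicting $\phi(u)=1$.

Suppose instead that $\lambda<1/\kappa_-$. For $r\le\lambda$,
$$\Psi(\chi(r))=3\sin^3\alpha\int_0^r\frac{q^2\,dq}{|u-q|^4}\le\Big(\frac r{1-r}\Big)^3\sin^3\alpha\le A^3\Psi(\alpha).$$
For every $r$ we have $\pi-\chi>\alpha$, so the monotonicity of $\Psi/\sin^3$ gives $g^3\le\Psi(\pi-\chi)/\Psi(\alpha)$. Then (B.5) yields
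$$\gamma\int g^3dH_+\le1+\gamma(1-w)A^3=\gamma wB^3.$$
So (b) holds, again a contradiction.

**Step 4: The case of real $u$.** If $u<0$, then (A.2) gives $\gamma w=1$, which is excluded. Hence $u>0$, and (A.2) gives $H((u,\infty))=w$. Recall that $\phi(u)\le1$ and $\psi(u)=x$.

Suppose $\lambda>\kappa_+u$. Then $H_-$ is carried by $(0,u)$ and $H((u,\lambda))=0$. By dominated convergence, $\phi$ and $\psi$ are continuous on $[u,\lambda)$. We claim that $\phi<1$ immediately to the right of $u$.

The claim is clear if $\phi(u)<1$. If $w=0$, it holds because $\phi$ is strictly decreasing there. If $w=1$, then $B=\gamma^{-1/2}$ and $g<B$, so $\phi(u)<1$. It remains to treat $0<w<1$ with $\phi(u)=1$. Since $r^2/(u-r)^3=\zeta_u^2(1+\zeta_u)/u$, monotone convergence gives the one-sided derivative
$$\phi'(u+)=-\frac2u\Big(1+\gamma\int g^3dH_--\gamma\int g^3dH_+\Big),\tag{B.6}$$
which may equal $-\infty$. If it were nonnegative, we would have
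$$\gamma\int g^3dH_-\le\gamma wB^3-1=\gamma(1-w)A^3.$$
Then (a) would contradict $\phi(u)=1$. This proves the claim.

Since $\psi'=1-\phi$, there is a rational $\xi\in(u,\lambda)$ with $\phi(\xi)<1$ and $\psi(\xi)>x$. This contradicts (B.2).

Now suppose $\lambda<u/\kappa_-$. Then $H_+$ is carried by $(u,\infty)$ and $H((\lambda,u))=0$. We claim that $\phi<1$ immediately to the left of $u$. If $w=1$, then $\phi$ is strictly increasing there. If $w=0$, then $A=\gamma^{-1/2}$ and $\phi(u)<1$. If $0<w<1$ and $\phi(u)=1$, the right side of (B.6) is $\phi'(u-)$. Were it nonpositive, we would have
$$\gamma\int g^3dH_+\le1+\gamma(1-w)A^3=\gamma wB^3,$$
and (b) would give a contradiction. Thus some rational $\xi\in(\lambda,u)$ has $\phi(\xi)<1$ and $\psi(\xi)<x$, which contradicts (B.2).

This proves (B.3) and the theorem. ∎

## C Proof of Theorem 4.1

We may assume $\varepsilon<b-a$. We may also assume $\gamma\ne1$. Indeed, if $\gamma=1$, choose $\gamma'<1$ with $b/a<\kappa(\gamma',w)$, prove the result with $\lceil p/\gamma'\rceil$ observations, and discard the extra ones.

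Under $\mathbb Q_D$, the law of $X$ is invariant under left and right orthogonal transformations. Its conditional law given its singular values therefore does not depend on $D$. So it suffices to compare the laws of the singular values.

Fix $\tau\in(0,a)$ with $(b-\tau)/(a-\tau)<\kappa(\gamma,w)$. For $0\le t\le\tau$, set
$$a_t=a-\tau+t,\qquad b_t=b-\tau+t,\qquad H^t=(1-w)\delta_{a_t}+w\delta_{b_t}.$$
Let $u_t$, $F_t$ and $\varrho_t$ correspond to $(\gamma,H^t)$. Unsubscripted constants below depend only on $(\gamma,w,a,b,\tau)$.

**Step 1: The sample spectrum is one regular interval.** Consider any pair $(\gamma',H')$ such that $H'$ is supported in $[a_t,b_t]$ and $\gamma'$, $H'(\{a_t\})$, $H'(\{b_t\})$ are sufficiently close to $\gamma$, $1-w$, $w$. We show, uniformly over these pairs and over $t$, that the support of $F_{\gamma',H'}$ in $(0,\infty)$ is an interval $[x^-,x^+]$ and that
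$$x^-\ge c,\qquad\inf_{z\in\mathbb C^+}\operatorname{dist}(u(z),[a_t,b_t])\ge c,\qquad\varrho(x)\ge c\operatorname{dist}(x,\{x^-,x^+\})^{1/2}\ \text{ on }[x^-,x^+].\tag{C.1}$$

By (2.2), the two end atoms alone make $\phi>1$ on a fixed complex neighborhood of $[a_t,b_t]$. Since $\phi(u(z))<1$, the distance bound follows.

The function $\phi$ is strictly monotone on each real half-line outside $[a_t,b_t]$. Thus $\phi=1$ has exactly two real roots $\xi_-<a_t$ and $\xi_+>b_t$, and $|\phi'(\xi_\pm)|\ge c$. Since $\phi(0)=\gamma'$ is bounded away from one, $|\xi_-|\ge c$. By (A2), the support is $[x^-,x^+]$ with
$$x^\pm=\psi(\xi_\pm)=\gamma'\xi_\pm^2\int\frac{r\,dH'(r)}{(\xi_\pm-r)^2}\ge c .$$
The density is bounded by Lemma A.1, so also $x^+-x^-\ge c$.

For $x\in(x^-,x^+)$, write $u(x)=\alpha+i\beta$. If $\beta=0$, then $\phi(\alpha)\le1$ would put $x=\psi(\alpha)$ outside $(x^-,x^+)$. So $\beta>0$ and $\phi(\alpha+i\beta)=1$. By compactness, $\beta$ is bounded below unless $\alpha$ is near $\xi_-$ or $\xi_+$. Near $\xi_\pm$,
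$$c|\alpha-\xi_\pm|\le\phi(\alpha)-\phi(\alpha+i\beta)\le C\beta^2.$$
Since $\psi'(\xi_\pm)=0$, it follows that $|x-x^\pm|\le C|u(x)-\xi_\pm|^2\le C\beta^2$. This proves the last part of (C.1).

**Step 2: The two hypotheses.** Let $\mathcal K$ be the closure of the set of points $u_t(x)+\tau-t$, where $t\in[0,\tau]$ and $x$ is in the support of $\varrho_t$. By (C.1), $\mathcal K$ is compact and disjoint from $[a,b]$.

For any $\nu>0$, there are points $r_1,\dots,r_Q\in(a,a+\varepsilon)$ and real numbers $e_1,\dots,e_Q$ such that
$$E(\omega):=\int_a^b\frac{dr}{|\omega-r|^2}-\sum_{l=1}^Q\frac{e_l}{|\omega-r_l|^2}\quad\text{satisfies}\quad\sup_{\mathcal K}|E|\le\nu.\tag{C.2}$$
To see this, let $\mu$ be a finite signed measure on $\mathcal K$. The function $r\mapsto\int|\omega-r|^{-2}d\mu(\omega)$ is real analytic near $[a,b]$. If it vanishes on $(a,a+\varepsilon)$, it vanishes on $[a,b]$, and so does its integral over $[a,b]$. The Hahn–Banach theorem in $C(\mathcal K)$ now gives (C.2).

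Put $m=\lfloor\sqrt n\rfloor$. Let $D$ have $k$ entries equal to $b$, have $m$ entries equal to each $r_l$, and have all remaining entries equal to $a$. Form $D'$ by changing one entry $b$ to $a$ and each entry $r_l$ to $r_l+e_l/m$.

For large $n$, both spectra lie in $[a,b]$, $\lambda_k(D)=b$, and $\lambda_k(D')\le a+\varepsilon$. Moreover,
$$\sum_j|D_{jj}-D'_{jj}|\le b-a+\sum_l|e_l|.$$
Put $D_t=D-(\tau-t)I$ and $D'_t=D'-(\tau-t)I$. Step 1 applies to the spectral distributions of both, and each converges to $H^t$.

**Step 3: Coupling.** Let $s(0)$ and $s'(0)$ be the singular values of $D_0^{1/2}Z/\sqrt n$ and $D_0'^{1/2}Z/\sqrt n$, with the same $Z$. Run (A.1) from both starting points with the same Brownian motions, independent of $Z$. By (A5), $s(t)$ and $s'(t)$ have the laws of the singular values of $X/\sqrt n$ under covariances $D_t$ and $D'_t$, respectively.

The difference $v=s-s'$ satisfies
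$$\dot v_i=-\frac1{2n}\Big[\sum_{j\ne i}\Big\{\frac{v_i-v_j}{(s_i-s_j)(s_i'-s_j')}+\frac{v_i+v_j}{(s_i+s_j)(s_i'+s_j')}\Big\}+\frac{d\,v_i}{s_is_i'}\Big].$$
Every denominator is positive. Multiply by $\operatorname{sgn}v_i$, or by $2v_i$, and sum over $i$. This shows that $\|v\|_1$ is nonincreasing and that
$$\frac d{dt}\|v\|_2^2\le-\frac1n\sum_{i<j}\frac{(v_i-v_j)^2}{(s_i-s_j)(s_i'-s_j')}.\tag{C.3}$$
By Mirsky's inequality, $\|v(0)\|_1$ is at most the nuclear norm of $(D_0^{1/2}-D_0'^{1/2})Z/\sqrt n$. Hence
$$\|v(t)\|_1\le C_0\|Z\|_{\rm op}/\sqrt n.\tag{C.4}$$
Subscripted constants may depend on the choices made in (C.2).

For an integer $1\le L\le\sqrt N$, divide the indices into the blocks $\{i:(l-1)N/L<i\le lN/L\}$, $l=1,\dots,L$. Let $\Pi_L$ replace each coordinate of a vector by its block average.

By (C.1), a subinterval of the support of length $h$ has mass at least $ch^{3/2}$. Apply (A4) on a time grid of mesh $n^{-4}$. Between grid points, use the modulus of continuity of the matrix Brownian motion in (A5), separately for each process. We obtain events $\Omega_n$, with $\mathbb P(\Omega_n)\to1$, on which the following hold for all $t\le\tau$ and all such $L$:

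- $\|v(t)\|_1\le C_1$;
- within each block, the values of $s(t)$, and those of $s'(t)$, have diameter at most $CL^{-2/3}$.

Put $\mathcal E(t)=N\|v(t)\|_2^2$, which is nonincreasing. For a block $I$ with average $\bar v_I$,
$$\sum_{i<j,\ i,j\in I}(v_i-v_j)^2=|I|\sum_{i\in I}(v_i-\bar v_I)^2.$$
Keeping only pairs within blocks in (C.3), we find on $\Omega_n$ that
$$\mathcal E'\le-cL^{1/3}\big(\mathcal E-N\|\Pi_Lv\|_2^2\big),\qquad N\|\Pi_Lv\|_2^2\le2LC_1^2.\tag{C.5}$$

Initially $\mathcal E(0)\le NC_1^2$. Taking $L=\lfloor\sqrt N\rfloor$ gives $\mathcal E(\tau/8)\le3C_1^2\sqrt N$ for large $n$. After that time, and as long as $\mathcal E\ge8C_1^2$, take $L=\lfloor\mathcal E/(4C_1^2)\rfloor$. Then (C.5) gives $\mathcal E'\le-c_1\mathcal E^{4/3}$, so $\mathcal E^{-1/3}$ grows at least linearly. Therefore
$$\mathcal E(t)\le C_2\qquad\text{on }\Omega_n\text{ for all }t\in[\tau/4,\tau].\tag{C.6}$$

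**Step 4: Differences of linear statistics.** For a polynomial $f$, put
$$\Delta_f(t)=\sum_{i\le N}\{f(s_i(t)^2)-f(s'_i(t)^2)\}.$$
We claim that, for each $t$,
$$\Delta_f(t)\to\int f'G_t\varrho_t\,dx\ \text{ in }L^1,\qquad G_t(x)=|u_t(x)|^2E(u_t(x)+\tau-t).\tag{C.7}$$
By (C.2), $|G_t|\le C\nu$ on the support of $\varrho_t$.

First couple the two time-$t$ laws by a common $Z$, with rows $z_j^\top$. For $\theta\in[0,1]$, let $T_\theta=Z^\top\{\theta D_t+(1-\theta)D'_t\}Z/n$. Then
$$\operatorname{Tr}f(T_1)-\operatorname{Tr}f(T_0)=\int_0^1\sum_j(D_{jj}-D'_{jj})\,\frac{z_j^\top f'(T_\theta)z_j}n\,d\theta.\tag{C.8}$$
Suppose the diagonal entry attached to row $j$ in $T_\theta$ tends to $r\in[a_t,b_t]$. Remove that row by the Sherman–Morrison formula. By (A1) and the concentration of Gaussian quadratic forms, for $z\in\mathbb C^+$,
$$\frac{z_j^\top(T_\theta-z)^{-1}z_j}n\ \xrightarrow{\ \mathbb P\ }\ \frac{-1/u_t(z)}{1-r/u_t(z)}=\frac1{r-u_t(z)}.$$
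The limit is bounded on $\mathbb C^+$ by (C.1). It is therefore the Stieltjes transform of the density $|u_t|^2|u_t-r|^{-2}\varrho_t$, which is the kernel of Ledoit and Péché (2011).

All moments of $\|T_\theta\|_{\rm op}$ and $\|z_j\|_2^2/n$ are bounded. Hence $z_j^\top f'(T_\theta)z_j/n$ converges in $L^1$ to the integral of $f'$ against this density. Rows with the same $r_l$ are exchangeable, and the weights in (C.8) have bounded total mass. So (C.8) converges in $L^1$ to the limit in (C.7).

This proves (C.7) at $t=0$. For every $t$, it also shows that $\mathbb E\Delta_f(t)$ has the stated limit, because the expectation depends only on the marginal laws. It remains to show that $\Delta_f(t)$ converges in $L^1$ to some constant.

Put $P_j=\sum_is_i^{2j}$, define $P'_j$ likewise, and let $\Delta_j=P_j-P_j'$. Itô's formula gives
$$dP_j=\frac{2j}{\sqrt n}\sum_is_i^{2j-1}d\beta_i+\frac jn\Big[(j-1+d)P_{j-1}+\sum_{l=0}^{j-1}P_lP_{j-1-l}\Big]dt.$$
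By (C.4), the martingale part of $\Delta_j$ has variance $O(1/n)$. The drift of $\Delta_j$ is
$$\frac jn\Big[(j-1+d)\Delta_{j-1}+\sum_{l=0}^{j-1}\big(\Delta_lP_{j-1-l}+P'_l\Delta_{j-1-l}\big)\Big].$$
The quantities $P_l/n$ and $P_l'/n$ have deterministic limits by (A1). They and the $\Delta_l$ have moments of every order bounded uniformly in $n$ and $t$; for $\Delta_l$ this follows from (C.4). Start from $\Delta_0=0$ and use the convergence already proved at $t=0$. Induction on $j$ and dominated convergence then show that each $\Delta_j(t)$ has a deterministic $L^1$ limit. This proves (C.7).

**Step 5: The coupled distance is small.** Fix $t\in[\tau/4,\tau/2]$ and write $\gamma_*=\min(\gamma,1)$. For $y\in(0,1)$, define $\sigma_t(y)>0$ and $V_{n,t}(y)$ by
$$F_t((\sigma_t(y)^2,\infty))=\gamma_*y,\qquad V_{n,t}(y)=Nv_{\lceil Ny\rceil}(t).$$
The function $\sigma_t$ is continuous, strictly decreasing and bounded away from zero. By (A4) and Step 1, $s_{\lceil Ny\rceil}(t)$ and $s'_{\lceil Ny\rceil}(t)$ converge to $\sigma_t(y)$ in probability, uniformly in $y$.

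The mean value theorem and (C.4) give
$$\Delta_f(t)=\int_0^12\sigma_tf'(\sigma_t^2)V_{n,t}\,dy+o_{\mathbb P}(1).$$
The limit in (C.7) is the same integral with $V_{n,t}$ replaced by
$$V_t=\gamma_*G_t(\sigma_t^2)/(2\sigma_t),\qquad|V_t|\le C\nu.$$
The test functions $\sigma_tf'(\sigma_t^2)$ are dense in $L^2(0,1)$. On $\Omega_n$, we have $\|V_{n,t}\|_{L^2}^2=\mathcal E(t)\le C_2$ by (C.6). Thus $\int hV_{n,t}\,dy\to\int hV_t\,dy$ in probability for every $h\in L^2(0,1)$.

Take $h$ to be the indicators of $L$ equal subintervals. For fixed $L$, it follows that $N\|\Pi_Lv(t)\|_2^2$ converges in probability to a number at most $\|V_t\|_{L^2}^2\le C\nu^2$. This quantity is also bounded by $C_2$ on $\Omega_n$.

Apply Gronwall's inequality to (C.5) on $[\tau/4,\tau/2]$, followed by dominated convergence. We get
$$\limsup_n\mathbb E[\mathcal E(\tau/2);\Omega_n]\le C_2e^{-cL^{1/3}\tau/4}+C\nu^2.$$
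Letting $L\to\infty$ removes the first term.

Finally, given $s(\tau/2)$, the vector $s(\tau)$ has the law of the singular values of $\operatorname{diag}(s(\tau/2))+W_{\tau/2}/\sqrt n$, where the diagonal matrix is $p\times n$. The same holds for $s'$. These two Gaussian matrices are within $\sqrt{n/(\pi\tau)}\,\|v(\tau/2)\|_2$ in total variation. Hence
$$\limsup_nd_{TV}(\mathbb Q_D,\mathbb Q_{D'})\le C\limsup_n\mathbb E[\mathcal E(\tau/2);\Omega_n]^{1/2}\le C\nu.$$
The last constant does not depend on $\nu$ or on the choices in (C.2). Taking $\nu$ small completes the proof. ∎

## D Proofs of Theorem 4.2 and Corollary 4.1

**Part (i).** The estimator $T=1$ has risk at most $\log M$. If $\gamma w<1$, apply Theorem 3.1 with $\delta<1-\gamma w$. Clipping to $[M^{-1},M]$ cannot increase the loss, and it makes the loss bounded. The maximal risk is then at most $\frac12\log\kappa+o(1)$.

For the lower bound, take $M^{-1}\le a<b\le M$ with $b/a<\kappa$, and let $D,D'$ be as in Theorem 4.1. For any $T>0$,
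$$|\log(T/b)|+|\log(T/\lambda_k(D'))|\ge\log\{b/(a+\varepsilon)\}.$$
Integrate this against the common part of $\mathbb Q_D$ and $\mathbb Q_{D'}$. The maximal risk of any estimator is, for large $n$, at least
$$\tfrac12(1-\varepsilon)\log\{b/(a+\varepsilon)\}.$$
Let $\varepsilon\downarrow0$, and then let $b/a\uparrow\min(\kappa,M^2)$.

**Part (ii).** By Hölder's inequality,
$$(1-w)^{1/3}+w^{1/3}\kappa^{2/3}\le(1+\kappa)^{2/3},$$
with equality when $w=\kappa/(1+\kappa)$. So (2.1) gives $\kappa-1\le\sqrt\gamma(1+\kappa)$, and
$$\max_{0\le w\le1}\kappa(\gamma,w)=\frac{1+\sqrt\gamma}{1-\sqrt\gamma}=e^{2\operatorname{artanh}\sqrt\gamma},$$
attained at $w=(1+\sqrt\gamma)/2$. The upper bound follows from Theorem 3.1 with $\delta<1-\gamma$, or from the constant estimator. The lower bound is part (i) at this value of $w$.

**Corollary 4.1.** Apply Theorem 4.1 with tolerance $\varepsilon'$, choosing $a,b\in[M^{-1},M]$ so that $b/(a+\varepsilon')\ge\kappa-\varepsilon$. Under $\mathbb Q_D$, the interval contains $b$ with probability at least $1-\alpha-o(1)$. Under the same law, it contains $\lambda_k(D')$ with probability at least $1-\alpha-\varepsilon'-o(1)$. Thus $U/L\ge\kappa-\varepsilon$ with $\mathbb Q_D$-probability at least $1-2\alpha-\varepsilon'-o(1)$. The supremum over $\Sigma$ is at least this average, and $\varepsilon'$ can be arbitrarily small. ∎
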